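\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\pt}{c}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newtheorem*{cl}{Claim}

\begin{document}

\title[Koszul homology and multiplicity bounds]
{Koszul homology, F-thresholds, and multiplicity bounds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\fa$ and $J$ be generated by homogeneous systems of parameters in a
$d$-dimensional Cohen-Macaulay graded algebra over a field. Huneke,
Musta\c{t}\u{a}, Takagi and Watanabe showed that $\fa^N\subseteq J$ forces
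$e(\fa)\geq (d/(d+N-1))^d e(J)$. We give a short proof, whose only homological
step is to compute a Tor module from each of its two sides. By a separate
argument, we also prove the inequality between F-thresholds and multiplicities
that they conjectured for local rings of positive characteristic.
\end{abstract}

\maketitle

\section*{Introduction}

Let $(R,\fm)$ be a Noetherian local ring of dimension $d\geq 1$ and
characteristic $p>0$, and let $\fa$ and $J$ be $\fm$-primary ideals. The
F-threshold of $\fa$ with respect to $J$ records how high a power of $\fa$ is
needed to get inside the Frobenius power $J^{[q]}$, as $q$ runs through the
powers of $p$. In the notation of \cite{HMTW},
\[
\nu^J_{\fa}(q):=\max\{t\mid \fa^t\not\subseteq J^{[q]}\},\qquad
\pt^J_-(\fa):=\liminf_{q\to\infty}\frac{\nu^J_{\fa}(q)}{q}.
\]
(The sequence converges by \cite{DNP}, but we do not need this.) Huneke,
Musta\c{t}\u{a}, Takagi and Watanabe conjectured in
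\cite[Conjecture~5.1]{HMTW} that whenever $J$ is generated by a system of
parameters,
\begin{equation}\label{eq_conj}
e(\fa)\geq\left(\frac{d}{\pt^J_-(\fa)}\right)^d e(J).
\end{equation}
This is modeled on the bounds for the log canonical threshold in \cite{dFEM}
and for the F-pure threshold in \cite{TW}.

Their main result in this direction, \cite[Theorem~5.8]{HMTW}, holds in every
characteristic. It says that if $\fa$ and $J$ are generated by homogeneous
systems of parameters in a $d$-dimensional Cohen-Macaulay graded algebra over
a field, and if $\fa^N\subseteq J$, then
\begin{equation}\label{eq_main}
e(\fa)\geq\left(\frac{d}{d+N-1}\right)^d e(J).
\end{equation}
Our purpose is to give a short proof of this theorem; see
Theorem~\ref{homogeneous}.

The proof in \cite{HMTW} rests on $d$ inequalities between degrees. For all
but the last, one introduces an auxiliary ideal generated by monomials in the
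generators of $\fa$, resolves it by a Taylor complex, maps this complex to the
Koszul resolution of $R/J$, and shows by means of Tor that the top component
of the map is nonzero. The last inequality comes from linkage, and an
inductive lemma combines them all. Huneke, Takagi and Watanabe
\cite[\S2]{HTW}, following a suggestion of Dao, eliminated linkage and kept
the other steps. Theirs is the simplest earlier proof that we know. They also
removed the Cohen-Macaulay hypothesis, using big Cohen-Macaulay algebras and
reduction mod $p$.

We take from these papers the choice of a monomial outside $J$, the form of
the degree inequalities, and the final comparison of means. Our observation is
that each inequality follows at once from the classical symmetry of Tor. One
Koszul complex exhibits a nonzero class of known degree, and the other shows
that there are no classes of small degree. The auxiliary ideals, the Taylor
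complexes, the comparison maps and the proof of their nonvanishing are no
longer needed, and summation by parts replaces the inductive lemma.

We also prove (\ref{eq_conj}) in general, in Theorem~\ref{local}. As far as we
know, it was previously available only in special cases, such as the graded
case above and the case of an ideal $J$ generated by powers of a regular
system of parameters \cite[Theorem~5.6]{HMTW} (see \cite{RS} for a
characteristic zero version of the latter). The proof measures colengths by
convex sets attached to valuations of rank $d$, an idea of Okounkov that was
developed for local rings in \cite{KK}, \cite{Cu} and \cite{HJ}. It ends with
the hyperplane argument of \cite{dFEM}, \cite{TW} and \cite{HMTW}. The
additional point is to use all the extensions to $R$ of a monomial valuation
in the generators of $J$, which produces $e(J)$ convex sets at once.

We collect notation and standard facts in \S1. The short proof of
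(\ref{eq_main}) is given in \S2. The proof of (\ref{eq_conj}) occupies \S3,
and neither of these two sections depends on the other.

\section{Preliminaries}

Rings are commutative and Noetherian, except for the valuation rings and their
intersections in \S3. We write $\ell$ for length, and
$e(I)=\lim_{t\to\infty}d!\,\ell(R/I^t)/t^d$ for the multiplicity of an ideal
$I$ of finite colength. For $u\in\N^d$ we put $x^u=x_1^{u_1}\cdots x_d^{u_d}$.
Vectors are ordered lexicographically, that is, by the first coordinate in
which they differ.

Let $R=\bigoplus_{n\geq0}R_n$ be a Cohen-Macaulay graded ring of dimension
$d$, with $R_0$ a field. Every homogeneous system of parameters is a regular
sequence, and the multiplicity of the ideal it generates equals its colength
(see \cite{BH}). Suppose that $\fa$ and $J$ are generated by two such systems,
of degrees $a_1,\ldots,a_d$ and $b_1,\ldots,b_d$. The Hilbert series satisfy
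\[
\frac{H_{R/\fa}(t)}{\prod_i(1-t^{a_i})}=H_R(t)
=\frac{H_{R/J}(t)}{\prod_i(1-t^{b_i})}.
\]
Multiplying by $(1-t)^d$ and letting $t$ tend to $1$ gives the well-known
formula
\begin{equation}\label{eq_ratio}
\frac{e(J)}{e(\fa)}=\frac{b_1\cdots b_d}{a_1\cdots a_d}.
\end{equation}

\section{The multiplicity bound in graded rings}

\begin{thm}[{\cite[Theorem~5.8]{HMTW}}]\label{homogeneous}
Let $R=\bigoplus_{n\geq0}R_n$ be a Cohen-Macaulay graded ring of dimension
$d\geq1$, where $R_0$ is any field. Suppose that each of the ideals $\fa$ and
$J$ is generated by a homogeneous system of parameters, and that
$\fa^N\subseteq J$. Then
\[
e(\fa)\geq\left(\frac{d}{d+N-1}\right)^d e(J).
\]
\end{thm}

\begin{cor}[{\cite[Corollary~5.9]{HMTW}}]
If moreover $R_0$ has characteristic $p>0$, then $\fa$ and $J$ satisfy
\textup{(\ref{eq_conj})}.
\end{cor}

\begin{proof}
As in \cite{HMTW}, apply the theorem to $\fa$ and $J^{[q]}$, with
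$N=\nu^J_{\fa}(q)+1$. Since $e(J^{[q]})=q^de(J)$, we obtain
$(d+\nu^J_{\fa}(q))/q\geq d\,(e(J)/e(\fa))^{1/d}$. Now let $q$ tend to
infinity.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{homogeneous}]
Write $\fa=(x_1,\ldots,x_d)$ and $J=(f_1,\ldots,f_d)$, with homogeneous
generators of degrees $a_1\leq\dots\leq a_d$ and $b_1\leq\dots\leq b_d$,
respectively. The set of $u\in\N^d$ with $x^u\notin J$ contains $0$, and each
of its elements satisfies $u_1+\dots+u_d\leq N-1$. Let $u$ be its
lexicographically largest element.

\begin{cl}
For $1\leq i\leq d$, the number
$s_i:=\sum_{j\leq i}\bigl((u_j+1)a_j-b_j\bigr)$ is nonnegative.
\end{cl}

\begin{proof}[Proof of Claim]
Put $\fb=(x_1,\ldots,x_i)$ and $z=x_1^{u_1}\cdots x_i^{u_i}$. Since $z$
divides $x^u$, we have $z\notin J$. For $j\leq i$, the exponent of $x_jz$ is
lexicographically larger than $u$, so $x_jz\in J$. Thus $z$ is nonzero in
$(J:\fb)/J$.

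We compute the graded module $T=\Tor_i^R(R/\fb,R/J)$ in two ways. Resolving
$R/\fb$ by the Koszul complex on $x_1,\ldots,x_i$ gives
\[
T\cong\bigl((J:\fb)/J\bigr)(-a_1-\dots-a_i),
\]
so $T$ is nonzero in degree $\deg z+a_1+\dots+a_i=\sum_{j\leq i}(u_j+1)a_j$.
Resolving $R/J$ by the Koszul complex on $f_1,\ldots,f_d$ shows that $T$ is a
subquotient of
\[
\bigoplus_{j_1<\dots<j_i}(R/\fb)(-b_{j_1}-\dots-b_{j_i}),
\]
so $T$ is zero in degrees less than $b_1+\dots+b_i$. Hence $s_i\geq0$.
\end{proof}

Put $s_0=0$. Summation by parts gives
\[
\sum_{i=1}^d\Bigl(u_i+1-\frac{b_i}{a_i}\Bigr)
=\sum_{i=1}^d\frac{s_i-s_{i-1}}{a_i}
=\frac{s_d}{a_d}+\sum_{i=1}^{d-1}
s_i\Bigl(\frac1{a_i}-\frac1{a_{i+1}}\Bigr)\geq0.
\]
By the inequality of arithmetic and geometric means and (\ref{eq_ratio}), we
conclude that
\[
d+N-1\geq\sum_{i=1}^d(u_i+1)\geq\sum_{i=1}^d\frac{b_i}{a_i}
\geq d\left(\frac{e(J)}{e(\fa)}\right)^{1/d}.\qedhere
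\]
\end{proof}

\section{F-thresholds and multiplicity in local rings}

We now leave the graded setting and prove the conjecture itself.

\begin{thm}\label{local}
Let $(R,\fm)$ be a Noetherian local ring of characteristic $p>0$ and dimension
$d\geq1$. For every $\fm$-primary ideal $\fa$ and every ideal $J$ generated by
a system of parameters, we have
\[
\pt^J_-(\fa)\geq d\left(\frac{e(J)}{e(\fa)}\right)^{1/d}.
\]
Equivalently, \textup{(\ref{eq_conj})} holds.
\end{thm}

The following consequence answers, in positive characteristic, the question
raised in the introduction of \cite{HTW}.

\begin{cor}\label{cor_local}
In the setting of Theorem~\ref{local}, if $\fa^N\subseteq J$, then
\textup{(\ref{eq_main})} holds.
\end{cor}

\begin{proof}
After replacing $R$ by $R[X]_{\fm R[X]}$, we may assume that the residue field
is infinite. Then $\fa$ has a reduction $\fb=(x_1,\ldots,x_d)$, and
$e(\fb)=e(\fa)$. If $\sum_iu_i\geq(d+N-1)q$, then
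$\sum_i\lfloor u_i/q\rfloor>N-1$, so that
$x^u\in(\fb^N)^{[q]}\subseteq J^{[q]}$. Therefore $\pt^J_-(\fb)\leq d+N-1$,
and we apply the theorem to $\fb$.
\end{proof}

We use the following standard facts from \cite[Ch.~VI, \S8]{Bo}. Let $v$ be a
valuation on a field $K$, let $L/K$ be a finite extension, and let $B$ be the
integral closure in $L$ of the valuation ring of $v$. For an extension $w$ of
$v$ to $L$, let $r_w$ be the product of its ramification index and its residue
degree.
\begin{enumerate}
\item[(V1)] There are finitely many extensions $w$. They correspond
bijectively to the maximal ideals $\fm_w$ of $B$, the valuation ring of $w$
being $B_{\fm_w}$.
\item[(V2)] For each $w$ there are $r_w$ elements $y\in L^\times$ such that
$w(\sum_yc_yy)=\min_yw(c_yy)$ for all $c_y\in K$. (Multiply elements whose
values represent the cosets of the value group of $v$ by lifts of a basis of
the residue field extension.)
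\item[(V3)] If the valuation ring of $v$ is a DVR and $B$ is finite over it,
then $\sum_wr_w=[L:K]$.
\end{enumerate}

Let $A=k[[f_1,\ldots,f_d]]$ be a power series ring over a field, with fraction
field $K$. Sending a nonzero series to the lexicographically smallest exponent
occurring in it defines a valuation $v\colon K^\times\to\Z^d$. We regard its
extensions to a finite extension of $K$ as taking values in $\Q^d$, and we put
$v(0)=\infty$.

\begin{lem}\label{basis}
Let $L/K$ be a field extension of finite degree $r$. There are a $K$-basis
$h_1,\ldots,h_r$ of $L$ and extensions $v_1,\ldots,v_r$ of $v$ to $L$, not
necessarily distinct, with the following property. If $g=\sum_jc_jh_j\neq0$,
with $c_j\in K$, and if $i$ is an index for which $v_i(c_ih_i)$ is smallest,
then
\[
\min_jv_j(g)=v_i(g)=v_i(c_ih_i).
\]
\end{lem}

\begin{proof}
We first show that $\sum_wr_w=r$, by induction on $d$, the case $d=0$ being
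trivial. The valuation $v$ is the composite of the $f_1$-adic valuation $V$
with the lexicographic valuation $v'$ on the residue field $K'$ of $V$, which
is the fraction field of $k[[f_2,\ldots,f_d]]$. The extensions $w$ of $v$ are
therefore the composites of an extension $W$ of $V$ with an extension $w'$ of
$v'$ to the residue field $L_W$ of $W$. Moreover $r_w=e_Wr_{w'}$, where $e_W$
is the ramification index of $W$. By induction,
$\sum_wr_w=\sum_We_W[L_W:K']$. The integral closure of a complete local domain
in a finite extension of its fraction field is a finite module
\cite[Theorem~4.3.4]{HS}. Hence (V3) applies to $V$, whose valuation ring is
$A_{(f_1)}$, and the last sum is $r$.

Next, given an extension $w$ and $y\in L^\times$, we find $h\in L$ such that
\begin{equation}\label{eq_approx}
w(h-y)>w(y),\qquad w'(h)>w(y)\ \text{ for every extension }w'\neq w.
\end{equation}
Choose $n\geq1$ and $a\in K$ with $v(a)=nw(y)$, and put $z=y^n/a$. Since
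$w(z)=0$, by (V1) there is $b\in B\smallsetminus\fm_w$ with $bz\in B$. The
Chinese remainder theorem gives $b'\in B$ with $bb'\equiv1$ modulo $\fm_w$ and
$b'\in\fm_{w'}$ for all $w'\neq w$. Take $h=bb'y$. The first condition in
(\ref{eq_approx}) is clear, and the second follows from
\[
n\bigl(w'(h)-w(y)\bigr)=(n-1)w'(bb')+w'(bb'z)>0.
\]

For each $w$, replace the $r_w$ elements $y$ of (V2) by elements $h$ as in
(\ref{eq_approx}). This changes neither their $w$-values nor the equality in
(V2). We get $r$ elements $h_1,\ldots,h_r$ in all, and we let $v_j$ be the
extension used to construct $h_j$.

Suppose that $g=\sum_jc_jh_j$, with the $c_j$ not all zero, and let
$\gamma=v_i(c_ih_i)$ be the least of the values $v_j(c_jh_j)$. Fix an
extension $w$. By (\ref{eq_approx}), each term $c_jh_j$ with $v_j\neq w$ has
$w$-value greater than $\gamma$. By (V2), the sum of the remaining terms has
$w$-value at least $\gamma$, with equality if $w=v_i$. Hence $w(g)\geq\gamma$
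for all $w$, and $v_i(g)=\gamma$. In particular $g\neq0$, so the $h_j$ form a
basis.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{local}]
Fix a real number $c>\pt^J_-(\fa)$. Then for infinitely many $q$,
\begin{equation}\label{eq_contain}
\fa^t\subseteq J^{[q]}\quad\text{for all integers }t\geq cq.
\end{equation}
It suffices to deduce from this that $e(\fa)\geq(d/c)^de(J)$.

Condition (\ref{eq_contain}) passes to the completion of $R$ and to its
quotients. By the associativity formula for multiplicities
\cite[Theorem~11.2.4]{HS}, we may thus assume that $R$ is a complete local
domain. Choose a coefficient field $k$ and write $J=(f_1,\ldots,f_d)$. Then
$R$ is finite over the power series ring $A=k[[f_1,\ldots,f_d]]$, of rank
$r=e(J)$.

Apply Lemma~\ref{basis} to the fraction field of $R$. Its conclusion is
unaffected if we multiply the $h_j$ by nonzero elements of $A$, so we may
assume that $h_j\in R$. Choose a nonzero $\delta\in A$ with
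$\delta R\subseteq\bigoplus_jAh_j$, and put $\gamma_j=v_j(h_j)$ and
$\mu(g)=\min_jv_j(g)$.

\begin{cl}
If $t\geq1$ and $0\neq g\in\fa^t$, then some coordinate of $\mu(g)$ is at
least $t/c$.
\end{cl}

\begin{proof}[Proof of Claim]
Take $q$ as in (\ref{eq_contain}) and let $m=\lceil cq/t\rceil$. Then
$g^m\in J^{[q]}$, so $\delta g^m=\sum_jc_jh_j$ with
$c_j\in(f_1^q,\ldots,f_d^q)A$. By Lemma~\ref{basis}, there is $j$ with
$c_j\neq0$ and
\[
v(\delta)+m\mu(g)=\mu(\delta g^m)=v(c_j)+\gamma_j.
\]
Some coordinate of $v(c_j)$ is at least $q$. Hence the largest coordinate of
$\mu(g)$ is at least $(q-C)/m$, where $C$ does not depend on $q$. This bound
tends to $t/c$ as $q$ tends to infinity.
\end{proof}

For $1\leq i\leq r$, let $P_i\subseteq\R^d$ be the closure of the set
\[
\{\,v_i(g)/t\mid t\geq1,\ 0\neq g\in\fa^t,\ v_i(g)=\mu(g)\,\}.
\]
The condition $v_i(g)=\mu(g)$ is preserved by products. By considering
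$g^m(g')^{m'}$, we see that with any two points, the displayed set contains
all their rational convex combinations. Thus $P_i$ is convex. If $M$ is such
that $f_1^M,\ldots,f_d^M\in\fa$, then $P_i$ contains $M$ times each standard
basis vector.

By the claim, $P_i$ misses the open convex set $U=(-\infty,1/c)^d$, so a
hyperplane separates the two. A linear form that is bounded above on $U$ has
nonnegative coefficients. Hence there is a linear form
$\lambda_i(u)=\sum_l\alpha_{il}u_l$ with
\[
\alpha_{il}\geq0,\qquad\sum_l\alpha_{il}=1,\qquad
\lambda_i\geq\sup_U\lambda_i=1/c\ \text{ on }P_i.
\]
In particular $M\alpha_{il}\geq1/c$, so every $\alpha_{il}$ is positive.

We now show that for every $t\geq1$, the elements
\begin{equation}\label{eq_indep}
f^uh_i,\quad\text{with }1\leq i\leq r,\ u\in\N^d
\text{ and }\lambda_i(u+\gamma_i)<t/c,
\end{equation}
are linearly independent over $k$ modulo $\fa^t$. Suppose that a nontrivial
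combination $g=\sum_jc_jh_j$ of them lies in $\fa^t$. By Lemma~\ref{basis}, we
have $g\neq0$ and $\mu(g)=v_i(g)=v(c_i)+\gamma_i$ for some $i$ with
$c_i\neq0$. Then $(v(c_i)+\gamma_i)/t\in P_i$, so that
$\lambda_i(v(c_i)+\gamma_i)\geq t/c$. This is a contradiction, because
$v(c_i)$ is one of the exponents allowed in (\ref{eq_indep}).

For a fixed $i$, the number of such exponents is asymptotic, as $t$ tends to
infinity, to the volume $(t/c)^d/(d!\,\alpha_{i1}\cdots\alpha_{id})$ of the
simplex $\{u\in\R_{\geq0}^d\mid\lambda_i(u)\leq t/c\}$. The inequality of
arithmetic and geometric means gives $\alpha_{i1}\cdots\alpha_{id}\leq d^{-d}$.
Since $\ell(R/\fa^t)=\dim_kR/\fa^t$, we conclude that
\[
e(\fa)\geq\sum_{i=1}^r\frac{1}{c^d\,\alpha_{i1}\cdots\alpha_{id}}
\geq r\left(\frac dc\right)^d=\left(\frac dc\right)^de(J).\qedhere
\]
\end{proof}

\begin{rem}
Theorem~\ref{local} contains \cite[Theorem~5.6]{HMTW}, and its proof uses
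neither test ideals nor Gr\"obner deformations. After localization,
Corollary~\ref{cor_local} also recovers the extension of
Theorem~\ref{homogeneous} to graded rings that are not Cohen-Macaulay
\cite{HTW}, provided that the characteristic is positive. We do not reprove
that extension in characteristic zero.
\end{rem}

\end{document}
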